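\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\sigma}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lk}{\operatorname{lk}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\title[Left-orderable Artin groups]{Artin groups of FC type and of large type are left-orderable}
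\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Artin group of spherical type is left-orderable, including those of types $E_6$, $E_7$ and $E_8$. More generally, we prove that all Artin groups of FC type and all Artin groups of large type are left-orderable. The main step holds for an arbitrary Artin group: its projection onto the Coxeter group factors through a left-orderable group, so that it is left-orderable if and only if its pure subgroup is. In large type, we order the pure subgroup by assembling it from torus necklace groups. As an application, all irreducible complex braid groups are left-orderable, with five possible exceptions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A group is \textit{left-orderable} if it has a total order which is invariant under left multiplication. The braid group $B_3$ has this property for a topological reason: it is the group of the trefoil, and link groups are left-orderable (see \cite{HS}). In this article we use the topology available in rank two to order Artin groups of arbitrary rank.

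Let $S$ be a finite set and let $(m_{st})_{s,t\in S}$ be a Coxeter matrix. The associated \textit{Artin group} is
\[
A=\langle\, \s_s,\ s\in S \mid \underbrace{\s_s\s_t\s_s\cdots}_{m_{st}}=\underbrace{\s_t\s_s\s_t\cdots}_{m_{st}}\ \text{ for $s\neq t$ and $m_{st}\neq\infty$}\,\rangle .
\]
Killing the squares of the generators gives the Coxeter group $W$, and the kernel $P$ of $A\to W$ is the \textit{pure Artin group}. For $T\subset S$, we write $A_T$, $W_T$ and $P_T$ for the groups defined by the restricted matrix. The subset $T$ is \textit{free of infinity} if $m_{st}\neq\infty$ for all $s,t\in T$. The group $A$ is of \textit{spherical type} if $W$ is finite, of \textit{FC type} if $W_T$ is finite whenever $T$ is free of infinity, and of \textit{large type} if $m_{st}\geq 3$ for all $s\neq t$.

Dehornoy proved in \cite{Dehornoy} that the braid groups are left-orderable. This raised the problem of deciding which Artin groups are, and first of all whether those of spherical type are (see \cite[Chapter XVI]{DDRW}, \cite{MR} and \cite{AP}, and see \cite{FG} for recent work on orders and Garside structures). The classical tool is the following extension of Dehornoy's theorem:

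\begin{theorem}[{\cite{RW}, see also \cite{SW}}]\label{ThmRW}
Let $\Sigma$ be a compact oriented surface, each component of which has non-empty boundary. The group $\Mod(\Sigma)$ of isotopy classes of homeomorphisms fixing $\partial\Sigma$ pointwise is left-orderable.
\end{theorem}

The Artin groups of type $D_n$ embed in such mapping class groups by \cite{PV}. Using the embeddings of \cite{Crisp}, this also settles types $B_n$, $I_2(m)$ and $H_3$, and reduces the spherical problem to type $E_8$ (see \cite{MR}). However, Wajnryb showed in \cite{Wajnryb} that the Artin groups of types $E_6$, $E_7$ and $E_8$ have no embedding in a mapping class group sending the generators to Dehn twists. To our knowledge, these three types have remained open. Outside spherical type, left-orderability is known for instance for right-angled Artin groups \cite{DT}, for the Artin groups which are link groups \cite{Brunner}, and for the groups of FC type or of large type whose finite labels $m_{st}$ ($s\ne t$) are all even, which are poly-free by \cite{BMP} and \cite{Blasco}.

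More is known about pure Artin groups. From the linearity theorem of \cite{CW} and \cite{Digne}, Marin deduced the following:

\begin{theorem}[{\cite{Marin}}]\label{ThmMarin}
Pure Artin groups of spherical type are residually torsion-free nilpotent. In particular, they are left-orderable.
\end{theorem}

This does not order $A$ by itself, since a torsion-free group with a left-orderable subgroup of finite index need not be left-orderable. Our first result is that this difficulty never occurs between $P$ and $A$, even when $W$ is infinite:

\begin{theorem}[Theorem \ref{ThmPure}]\label{IntroPure}
For every Artin group $A$, the projection $A\to W$ factors through a left-orderable quotient of $A$. In particular, $A$ is left-orderable if and only if $P$ is.
\end{theorem}

It follows that left-orderability satisfies a reduction principle of the kind established for other properties by Godelle and Paris in \cite{GPBasic}:

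\begin{theorem}[Theorem \ref{ThmInfinity}]\label{IntroInfinity}
An Artin group $A$ is left-orderable if and only if $A_T$ is left-orderable for every $T\subset S$ which is free of infinity.
\end{theorem}

We then solve the spherical problem, along with its extension to two of the main families of Artin groups:

\begin{theorem}[Corollaries \ref{CorSpherical} and \ref{CorFC} and Theorem \ref{ThmLarge}]\label{IntroMain}
All Artin groups of spherical type, of FC type or of large type are left-orderable.
\end{theorem}

Thus these groups act faithfully on $\R$ by increasing homeomorphisms, and their group algebras over any field have no zero divisors and only trivial units (see \cite{CR}). We do not settle the problem for all Artin groups (see Remark \ref{RemOpen}).

In rank two, braid groups are related to links by the following theorem of Haladjian. A \textit{torus necklace} is the union of a torus link with none, one or both of the core circles of the two solid tori bounded by its torus.

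\begin{theorem}[{\cite{Haladjian}}]\label{ThmHaladjian}
The braid group of a $J$-reflection group, and in particular of an irreducible complex reflection group of rank two, is the link group of a torus necklace. Braid reflections correspond to meridians under this isomorphism.
\end{theorem}

In higher rank the braid group is in general not a link group, but the walls of $W$ resemble the components of a link. This resemblance appears twice. To prove Theorem \ref{IntroPure}, we use linking numbers with orbits of walls. They show that the largest quotient of $W$ which is detected by left-orderable quotients of $A$ is a Coxeter group. It is therefore determined in rank two, where the non-injective representations of \cite{PV} and \cite{CP} suffice to compute it. To order $P$ in large type, we attach families of pure dihedral Artin groups one wall at a time; the wall can be regarded as the common core circle of a family of torus necklaces.

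Finally, Theorems \ref{IntroMain} and \ref{ThmHaladjian} together order almost all complex braid groups:

\begin{corollary}[Corollary \ref{CorComplex}]
The braid group of an irreducible complex reflection group other than $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$ and $G_{34}$ is left-orderable.
\end{corollary}

\section{Definitions and results about orders and Artin groups}

\subsection{Left-orderable groups}

We use the following standard facts without further mention (see \cite{CR}). Free groups and torsion-free nilpotent groups are left-orderable. Left-orderability passes to subgroups, to extensions and to arbitrary direct products. A group is left-orderable as soon as its finitely generated subgroups are.

\begin{definition}
Given a group $G$, we write $\Oo(G)$ for the intersection of the kernels of all morphisms from $G$ to left-orderable groups.
\end{definition}

Every morphism $G\to G'$ sends $\Oo(G)$ into $\Oo(G')$.

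\begin{lemma}\label{LemResidual}
Let $G$ be a group. The following hold:\\
(i) The group $G/\Oo(G)$ is left-orderable.\\
(ii) Every morphism from $\Oo(G)$ to a left-orderable group is trivial.
\end{lemma}

\begin{proof}
The group $G/\Oo(G)$ embeds in a product of left-orderable groups, which gives (i). The subgroup $\Oo(\Oo(G))$ is characteristic in $\Oo(G)$, hence normal in $G$. By (i), the group $G/\Oo(\Oo(G))$ is an extension of left-orderable groups. Hence $\Oo(\Oo(G))=\Oo(G)$, which is (ii).
\end{proof}

\begin{definition}[{\cite{ADS}}]
A subgroup $H$ of $G$ is \textbf{relatively convex} if the set $G/H$ has a $G$-invariant total order.
\end{definition}

\begin{remark}\label{RemConvex}
(i) The group $G$ is left-orderable if and only if $\{1\}$ is relatively convex. More generally, a normal subgroup with left-orderable quotient is relatively convex.\\
(ii) If $H$ is relatively convex in $K$ and $K$ is relatively convex in $G$, then $H$ is relatively convex in $G$. Indeed, the order of $K/H$ transports to each fibre of $G/H\to G/K$, and one orders $G/H$ lexicographically.
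\end{remark}

The next result is due to Antol\'in, Dicks and \v{S}uni\'c. We recall their argument, which is short.

\begin{proposition}[{\cite{ADS}}]\label{PropAmalgam}
Let $G=G_1*_HG_2$. If $H$ is relatively convex in $G_1$ and in $G_2$, then $G_1$ is relatively convex in $G$.
\end{proposition}

\begin{proof}
Orient the edges of the Bass--Serre tree from $G/G_1$ to $G/G_2$. The hypothesis provides a total order on the set of edges at each vertex, and this family of orders is $G$-invariant. Let $x\neq y$ be vertices, joined by the reduced path $e_1,\dots,e_n$. Count $+1$ or $-1$ for each $e_i$, according to whether or not the path follows its orientation. Count $+1$ or $-1$ for each $i<n$, according to whether or not $e_i<e_{i+1}$ at their common vertex. The total $c(x,y)$ is odd and satisfies $c(y,x)=-c(x,y)$.

Let $x,y,z$ be distinct. In $c(x,y)+c(y,z)+c(z,x)$, all terms cancel except those of the turns at the centre of the tripod spanned by $x,y,z$. There is either one such term, or there are three which are not all equal. The sum is thus $\pm1$. Hence $c(x,y)>0$ and $c(y,z)>0$ imply $c(x,z)>0$. The relation $c(x,y)>0$ is therefore a $G$-invariant total order on the vertices, and we restrict it to $G/G_1$.
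\end{proof}

\subsection{Artin groups}\label{SectionArtin}

Write $R$ for the set of reflections of $W$, that is, the conjugates of elements of $S$. The Cayley graph of $W$ has one edge $\{w,ws\}$ for each coset of each $W_{\{s\}}$.

\begin{definition}
The \textbf{wall} of $r\in R$, also denoted by $r$, is the set of edges $\{w,ws\}$ such that $wsw^{-1}=r$. It \textbf{crosses} a subset of $W$ if this subset contains one of its edges. A subset of $W$ is \textbf{convex} if it contains every geodesic between two of its elements.
\end{definition}

We need the following classical facts (see \cite[Chapters 2, 3 and 5]{AB}).

\begin{proposition}\label{PropWalls}
(i) Removing the wall $r$ from the Cayley graph leaves two components, called half-spaces. They are convex, and left multiplication by $r$ exchanges them. A path is a geodesic if and only if it meets each wall at most once.\\
(ii) A convex set is the intersection of the half-spaces containing it. Every finite subset of $W$ lies in a finite convex set.\\
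(iii) A coset $f=wW_T$ is convex. Every $x\in W$ has a projection $x'\in f$, which lies on a geodesic from $x$ to any given element of $f$. No wall crossing $f$ separates $x$ from $x'$.
\end{proposition}

\begin{theorem}[{\cite[Theorem 1.5.1]{BB}}]\label{ThmDeletion}
Let $G$ be a group generated by a set $S$ of elements of order two. Assume that from every word in $S$ which is not of minimal length for the element it represents, one can delete two letters without changing this element. Then $(G,S)$ is a Coxeter system.
\end{theorem}

\begin{theorem}[{\cite{vdL} and \cite[Theorem 2.2]{GP}}]\label{ThmRetraction}
Let $T\subset S$. The natural morphism $A_T\to A$ is injective, and there is a morphism $P\to P_T$ which is the identity on $P_T=P\cap A_T$.
\end{theorem}

\begin{notation}
We write $g\mapsto\overline g$ for the projection $A\to W$, and $N$ for the image of $\Oo(A)$ in $W$. It is a normal subgroup of $W$.
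\end{notation}

\section{Mapping class groups}

In this section we show that $N$ is invisible in rank two:

\begin{proposition}\label{PropRankTwo}
No element of $S$ lies in $N$, and for all $s\neq t$ in $S$ the image of $st$ in $W/N$ has order $m_{st}$.
\end{proposition}

The proof uses a representation of $A$ by products of Dehn twists. Up to some additional annuli, it is the one used by Crisp and Paris in \cite{CP}, which combines the constructions of \cite{Crisp} and \cite{PV}. Until the proof of Proposition \ref{PropRankTwo}, we assume that $S$ is free of infinity.

\begin{definition}
Let $n\geq 1$ be a common multiple of the integers $m_{st}-1$, $s\neq t$. We define a simple graph $\Lambda$ as follows:\\
(i) Take $n$ vertices of colour $s$ for each $s\in S$.\\
(ii) For each pair $\{s,t\}$ with $m=m_{st}\geq3$, arrange the $2n$ vertices of colours $s$ and $t$ into disjoint paths with $m-1$ vertices and alternating colours. This is done by taking $n/(m-1)$ paths starting with each of the two colours. We call them the \textbf{$\{s,t\}$-paths}.\\
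(iii) For each coloured vertex $v$, add an uncoloured vertex $v^*$ joined only to $v$.
\end{definition}

Take an oriented annulus with core curve $a_v$ for each vertex $v$ of $\Lambda$. For each edge, plumb the two corresponding annuli along a square, respecting orientations and using disjoint squares for distinct edges. The result is a compact oriented surface $\Sigma$, each component of which has non-empty boundary. Two distinct curves $a_u$ and $a_v$ meet once transversally if $u$ and $v$ are adjacent, and are disjoint otherwise. The surface retracts by deformation onto the union of the curves $a_v$, which is a graph in which they are edge-disjoint cycles. Hence the classes $[a_v]\in H_1(\Sigma;\F_2)$ are linearly independent. Write $\tau_v$ for the right Dehn twist along $a_v$.

\begin{lemma}\label{LemTwists}
There is a morphism $\varphi:A\to\Mod(\Sigma)$ sending $\s_s$ to the product of the $\tau_v$ with $v$ of colour $s$. The resulting action of $A$ on $H_1(\Sigma;\F_2)$ factors through $W$.
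\end{lemma}

\begin{proof}
Twists along disjoint curves commute. Thus the products are well defined, and the relations with $m_{st}=2$ hold. Let $m=m_{st}\geq 3$. Twists coming from distinct $\{s,t\}$-paths commute, so we may check the relation on one path. The twists along its $m-1$ curves satisfy the relations of the standard generators $b_1,\dots,b_{m-1}$ of the $m$-strand braid group. Put $x=b_1b_3\cdots$ and $y=b_2b_4\cdots$. The products $xyx\cdots$ and $yxy\cdots$ with $m$ factors are both equal to the half twist (see \cite{BS}). This is the required relation.

The twist $\tau_v$ acts on $H_1(\Sigma;\F_2)$ by
\begin{equation}\label{EqTransvection}
z\mapsto z+(z\cdot[a_v])[a_v],
\end{equation}
and the square of this map is the identity. Since $\varphi(\s_s)$ is a product of commuting twists, $\s_s^2$ acts trivially.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropRankTwo}]
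\mbox{}\\
\fbox{The set $S$ is free of infinity:} By Theorem \ref{ThmRW} we have $\varphi(\Oo(A))=1$, so that $W/N$ acts on $H_1(\Sigma;\F_2)$. Let $v$ have colour $s$. By \eqref{EqTransvection}, the element $s$ sends $[a_{v^*}]$ to $[a_{v^*}]+[a_v]$, while every $t\neq s$ fixes $[a_{v^*}]$. Thus the elements of $S$ are non-trivial and distinct in $W/N$. This also settles the case $m_{st}=2$.

Let $m=m_{st}\geq 3$ and let $v_1,\dots,v_{m-1}$ be an $\{s,t\}$-path. The span of the $[a_{v_i}]$ is stable under $s$ and $t$. Identify it with the space of vectors of $\F_2^m$ with coordinate sum zero, by sending $[a_{v_i}]$ to $e_i+e_{i+1}$. Then $\tau_{v_i}$ acts as the transposition $(i,i+1)$, so $st$ acts as an $m$-cycle. Since $m\geq3$, the symmetric group acts faithfully on this space. Hence $st$ has order $m$ in $W/N$.

\noindent\fbox{General case:} For $m\geq2$, let $A'$, $W'$ and $N'$ be obtained by replacing every infinite label by $m$. The projection $A\to A'$ sends $\Oo(A)$ into $\Oo(A')$, so it induces a morphism $W/N\to W'/N'$. By the first case, no element of $S$ lies in $N$, and $st$ has order $m_{st}$ in $W/N$ when $m_{st}$ is finite. When $m_{st}=\infty$, this order is at least $m$ for every $m$, so it is infinite.
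\end{proof}

\begin{remark}
The part of $\Sigma$ coming from an $\{s,t\}$-path is the fibre surface of the $(2,m_{st})$-torus link, whose group is $A_{\{s,t\}}$. The morphism $\varphi$ is in general not injective, by \cite{Wajnryb}. We only use what it detects in rank two.
\end{remark}

\section{Reduction to pure Artin groups}

\subsection{Linking numbers}

The goal of this subsection is the following result:

\begin{theorem}\label{ThmPure}
For every Artin group $A$ we have $\Oo(A)\subset P$. Thus $A\to W$ factors through the left-orderable group $A/\Oo(A)$, and $A$ is left-orderable if and only if $P$ is.
\end{theorem}

Let $\Z[R]$ be the free abelian group with basis $(e_r)_{r\in R}$, on which $W$ acts by conjugation of the indices. The assignment $\s_s\mapsto(e_s,s)$ extends to a morphism $A\to\Z[R]\rtimes W$, a construction which goes back to Tits \cite{Tits}. Indeed, for both sides of the relation between $\s_s$ and $\s_t$, the first coordinate is the sum of the $e_r$ over the $m_{st}$ reflections of $W_{\{s,t\}}$.

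\begin{definition}\label{DefLinking}
We write $\lambda:A\to\Z[R]$ for the first coordinate of this morphism, so that
\begin{equation}\label{EqCocycle}
\lambda(gh)=\lambda(g)+\overline g\cdot\lambda(h).
\end{equation}
For $g\in P$ and $r\in R$, the \textbf{linking number} $\lk_r(g)$ is half of the coefficient of $e_r$ in $\lambda(g)$.
\end{definition}

Since $\lambda(\s_s^2)=2e_s$, the induced morphism $A\to\F_2[R]\rtimes W$ factors through $W$. Hence $\lambda(g)$ modulo $2$ only depends on $\overline g$, and $\lk_r$ is a morphism $P\to\Z$.

Let $R/N$ be the set of orbits of $N$ acting on $R$ by conjugation, and write $[r]$ for the orbit of $r$. Since $N$ is normal, $W$ acts on $R/N$, and $N$ acts trivially. Write $\lambda_N:A\to\Z[R/N]$ for the map induced by $\lambda$. Its reduction modulo $2$ defines a map $\eta:W\to\F_2[R/N]$. Explicitly, for $s_1,\dots,s_k\in S$ we have
\begin{equation}\label{EqEta}
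\eta(s_1\cdots s_k)=\sum_{i=1}^k e_{[r_i]},\qquad\text{where } r_i=s_1\cdots s_{i-1}s_is_{i-1}\cdots s_1 .
\end{equation}

\begin{lemma}\label{LemEta}
The element $\eta(w)$ only depends on the image of $w$ in $W/N$.
\end{lemma}

\begin{proof}
By \eqref{EqCocycle}, the restriction of $\lambda_N$ to $\Oo(A)$ is a morphism. Its target is free abelian, so it is trivial by Lemma \ref{LemResidual} (ii). As $\Oo(A)$ maps onto $N$, the map $\eta$ vanishes on $N$. For $x\in N$ and $w\in W$ we get $\eta(xw)=\eta(x)+x\cdot\eta(w)=\eta(w)$.
\end{proof}

By Proposition \ref{PropRankTwo}, we may regard $S$ as a set of elements of order two in $W/N$.

\begin{lemma}\label{LemCoxeter}
The pair $(W/N,S)$ is a Coxeter system.
\end{lemma}

\begin{proof}
Let $s_1\cdots s_k$ be a word which represents the same element of $W/N$ as a word of length $l<k$. By Lemma \ref{LemEta} and Equation \eqref{EqEta} for the shorter word, $\eta(s_1\cdots s_k)$ has at most $l$ non-zero coordinates. With the notation of \eqref{EqEta}, it follows that $[r_i]=[r_j]$ for some $i<j$. Thus $r_i$ and $r_j$ are conjugate under $N$, so $r_ir_j\in N$. Now $r_ir_js_1\cdots s_k$ is represented in $W$ by the word obtained by deleting $s_i$ and $s_j$. This deletion therefore does not change the element of $W/N$, and Theorem \ref{ThmDeletion} applies.
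\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPure}]
By Lemma \ref{LemCoxeter} and Proposition \ref{PropRankTwo}, the pair $(W/N,S)$ is a Coxeter system with the same Coxeter matrix as $(W,S)$. Hence $W\to W/N$ is an isomorphism, that is, $\Oo(A)\subset P$. If $P$ is left-orderable, then $\Oo(A)=1$ by Lemma \ref{LemResidual} (ii), and $A$ is left-orderable by Lemma \ref{LemResidual} (i). The converse is clear.
\end{proof}

\subsection{Artin groups of spherical type and of FC type}

Theorems \ref{ThmMarin} and \ref{ThmPure} immediately give:

\begin{corollary}\label{CorSpherical}
Every Artin group of spherical type is left-orderable.
\end{corollary}

The pure Artin group retracts onto $P_T$, whereas $A$ need not retract onto $A_T$. Theorem \ref{ThmPure} allows us to use these retractions to remove the infinite labels.

\begin{theorem}\label{ThmInfinity}
An Artin group $A$ is left-orderable if and only if $A_T$ is left-orderable for every $T\subset S$ which is free of infinity.
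\end{theorem}

\begin{proof}
The condition is necessary since $A_T$ embeds in $A$. We prove that it is sufficient by induction on $|S|$. We may assume that $m_{st}=\infty$ for some $s,t\in S$. The presentation of $A$ and Theorem \ref{ThmRetraction} give
\begin{equation}\label{EqSplitting}
A=A_{S\setminus\{s\}}*_{A_{S\setminus\{s,t\}}}A_{S\setminus\{t\}}.
\end{equation}
Let $T$ be $S\setminus\{s\}$ or $S\setminus\{t\}$. By induction, $P_T$ is left-orderable. We have $\Oo(A)\subset P$ by Theorem \ref{ThmPure}, and the retraction $P\to P_T$ is trivial on $\Oo(A)$ by Lemma \ref{LemResidual} (ii). Hence
\[
\Oo(A)\cap A_T=\Oo(A)\cap P_T=1 .
\]
Being normal, $\Oo(A)$ meets every conjugate of $A_T$ trivially. It thus acts freely on the Bass--Serre tree of \eqref{EqSplitting}, so it is a free group. By Lemma \ref{LemResidual} (ii) it is trivial.
\end{proof}

Together with Corollary \ref{CorSpherical}, this proves:

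\begin{corollary}\label{CorFC}
Every Artin group of FC type is left-orderable.
\end{corollary}

\section{Necklaces and Artin groups of large type}

This section proves the remaining part of Theorem \ref{IntroMain}:

\begin{theorem}\label{ThmLarge}
Every Artin group of large type is left-orderable.
\end{theorem}

By Theorem \ref{ThmInfinity}, we may and do assume, until the end of the proof, that $3\leq m_{st}<\infty$ for all $s\neq t$.

\subsection{The torus necklace of a polygon}

\begin{definition}
A \textbf{polygon} is a coset $wW_{\{s,t\}}$ with $s\neq t$. It spans a cycle of length $2m_{st}$ in the Cayley graph.

Let $X$ be the covering of the presentation $2$-complex of $A$ with $\pi_1(X)=P$. Its set of vertices is $W$. For $C\subset W$, we write $X_C$ for the subcomplex formed by the cells all of whose vertices lie in $C$.
\end{definition}

The complex $X$ is the $2$-skeleton of the Salvetti complex. An edge $e=\{w,ws\}$ of the Cayley graph gives two oriented edges of $X$, from $w$ to $ws$ and from $ws$ to $w$, which form the circle $X_e$. The set of vertices of each $2$-cell is a polygon. The linking number $\lk_r$ of a loop is half of the algebraic number of its edges which lie over the wall $r$. In particular, it equals $1$ on $X_e$ if $e$ belongs to $r$. We also write $\lk_r$ for the induced morphism on $\pi_1(X_C)$ when $X_C$ is connected.

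\begin{lemma}\label{LemPolygon}
Let $f$ be a polygon crossed by a wall $r$ and let $\h$ be a half-space of $r$. The morphism $\pi_1(X_{f\cap\h})\to\pi_1(X_f)$ is injective, and its image is the kernel of $\lk_r$.
\end{lemma}

\begin{proof}
Up to translation, $f=W_{\{s,t\}}$. Put $m=m_{st}$, and let $U$ be the complement in $\C^2$ of the $m$ complexified mirrors of this dihedral group. Send each vertex of $X_f$ to a point of the corresponding real chamber. Send each oriented edge to a path which follows a segment and avoids the mirror it meets by a positive half-turn. By \cite{Brieskorn}, this extends to a map $X_f\to U$ inducing an isomorphism of fundamental groups.

Let $\ell$ be a real linear form which vanishes on the mirror of $r$ and is positive on the chambers of $f\cap\h$. Then $\lk_r$ is the winding number of $\ell$. The map $x\mapsto(\ell(x),x/\ell(x))$ identifies $U$ with $\C^*\times F$, where $F=U\cap\ell^{-1}(1)$ is a complex line with $m-1$ real points removed. Thus $\ker\lk_r=\pi_1(F)$. The $m$ chambers of $f\cap\h$ meet $F$ in the $m$ real intervals bounded by these points. Up to homotopy, $X_{f\cap\h}$ is therefore embedded in $F$ as a chain of $m-1$ circles, one around each removed point. This chain is a deformation retract of $F$.
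\end{proof}

\begin{remark}
The group $\pi_1(X_f)$ is the group of the $(m,m)$-torus link. Lemma \ref{LemPolygon} amounts to regarding this link as the torus necklace $\mathrm L^*(m-1,m-1)$ of \cite{Haladjian}, with the component of $r$ as core circle. The half-polygon carries the free group on the meridians of the $m-1$ other components.
\end{remark}

\subsection{The necklace of an extremal wall}

\begin{definition}\label{DefExtremal}
Let $D\subset W$ be finite and convex. A half-space $\h$ is \textbf{extremal} for $D$ if $\emptyset\neq D\cap\h\neq D$ and if there is no half-space $\h'$ such that $D\cap\h\subsetneq D\cap\h'\subsetneq D$.
\end{definition}

In this subsection we fix such $D$ and $\h$. We write $r$ for the wall of $\h$, and we put $D^+=D\cap\h$ and $D^-=D\setminus\h$. Both sets are convex.

We use the root system of $W$ (see \cite[Chapter 4]{BB}), with simple roots $\alpha_s$ and bilinear form $(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. For $w\in W$, let $\beta(w)$ be the positive root of the reflection $w^{-1}rw$. The edge $\{w,ws\}$ belongs to $r$ if and only if $\beta(w)=\alpha_s$, and otherwise $\beta(ws)=s\beta(w)$. The polygon $wW_{\{s,t\}}$ is crossed by $r$ if and only if $\supp\beta(w)\subset\{s,t\}$, and in this case it is stable under left multiplication by $r$.

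The following lemma is an instance of the dominance criterion of Brink and Howlett \cite{BH}.

\begin{lemma}\label{LemRoots}
Let $w\in W$ and let $s,t,u\in S$ be distinct, with $\supp\beta(w)=\{s,t\}$. No vertex is separated from $w$ both by $r$ and by the wall of the edge $\{w,wu\}$.
\end{lemma}

\begin{proof}
Write $\beta(w)=x\alpha_s+y\alpha_t$ and $m=m_{st}$. Both $x$ and $y$ are of the form $\sin(j\pi/m)/\sin(\pi/m)$ with $1\leq j\leq m-1$, so $x,y\geq1$. Since $m_{su},m_{tu}\geq3$, we get
\[
(\beta(w),\alpha_u)=-x\cos(\pi/m_{su})-y\cos(\pi/m_{tu})\leq-1 .
\]
Hence the reflections in $\beta(w)$ and $\alpha_u$ generate an infinite dihedral group, and infinitely many positive roots are non-negative combinations of $\beta(w)$ and $\alpha_u$. If both walls separated $wg$ from $w$, then $g^{-1}$ would send $\beta(w)$ and $\alpha_u$, hence all these roots, to negative roots. This is impossible, since an element of $W$ makes only finitely many positive roots negative.
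\end{proof}

\begin{lemma}\label{LemExtremal}
The following hold:\\
(i) Every edge of $D^-$ lies in a polygon which is crossed by $r$ and contained in $D$.\\
(ii) No polygon is contained in $D^-$.\\
(iii) We have $rD^-\subset D^+$.
\end{lemma}

\begin{proof}
Let $r'$ be the wall of an edge of $D^-$. Each half-space of $r'$ contains exactly one end of this edge. Since $\h$ is extremal, neither of them contains $D^+$. Thus
\begin{equation}\label{EqBothSides}
\text{both $D^+$ and $D^-$ have vertices on each side of $r'$.}
\end{equation}
Every vertex of $D^+$ is separated by $r$ from every vertex of $D^-$. Hence \eqref{EqBothSides} and Lemma \ref{LemRoots} show that, for $u\in S$,
\begin{equation}\label{EqSupport}
\text{if $w,wu\in D^-$ and $|\supp\beta(w)|=2$, then $u\in\supp\beta(w)$.}
\end{equation}

\noindent\fbox{Proof of (i):} Let $\{w,wu\}$ be an edge of $D^-$ with $|\supp\beta(w)|\leq2$. The set $T=\supp\beta(w)\cup\{u\}$ has exactly two elements. This follows from \eqref{EqSupport} if $\beta(w)$ is not simple, and from $\beta(w)\neq\alpha_u$ otherwise. Thus the edge lies in the polygon $wW_T$, which is crossed by $r$, and $|\supp\beta(wu)|\leq2$.

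Since $D$ is connected, it contains an edge of $r$, and $\beta$ is simple at the end of this edge which lies in $D^-$. Since $D^-$ is connected, it follows step by step that $|\supp\beta(w)|\leq2$ for all $w\in D^-$. Hence every edge of $D^-$ lies in a polygon $f$ crossed by $r$.

It remains to see that $f\subset D$. Let $r'$ be the wall of the edge in question. By \eqref{EqBothSides}, the set $D$ meets each of the four intersections of a side of $r$ with a side of $r'$. As $D$ is convex and meets $f$, the projection onto $f$ sends $D$ into $D\cap f$. By Proposition \ref{PropWalls} (iii), it preserves the sides of $r$ and of $r'$. Thus the convex set $D\cap f$ meets all four intersections. A non-empty proper convex subset of $f$ is a geodesic arc, which meets each of the walls $r$ and $r'$ at most once, and hence meets at most three of the four intersections. Therefore $D\cap f=f$.

\noindent\fbox{Proof of (ii):} Assume that $f=wW_{\{s,t\}}\subset D^-$, so that $r$ does not cross $f$. If $\beta$ were not simple at some vertex of $f$, its support would be $\{s,t\}$ by \eqref{EqSupport}, and $r$ would cross $f$. Thus $\beta$ is simple at every vertex of $f$, and $\beta(w)=\alpha_u$ with $u\notin\{s,t\}$. But $m_{su}\geq3$, so $\beta(ws)=s\alpha_u$ is not simple, a contradiction.

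\noindent\fbox{Proof of (iii):} If $D^-=\{w\}$, then $D$ contains an edge of $r$ with end $w$, and its other end is $rw$. Otherwise every $w\in D^-$ lies on an edge of $D^-$, hence by (i) in an $r$-stable polygon contained in $D$. In both cases $rw\in D\cap\h$.
\end{proof}

\begin{definition}
The \textbf{necklace} of $(D,\h)$ is the set $E=D^-\cup rD^-$.
\end{definition}

\begin{lemma}\label{LemNecklace}
The following hold:\\
(i) We have $X_D=X_{D^+}\cup X_E$ and $X_{D^+}\cap X_E=X_{rD^-}$, and these complexes are connected.\\
(ii) The morphism $\pi_1(X_{rD^-})\to\pi_1(X_E)$ is injective, and its image is the kernel of $\lk_r$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the set of edges of $r$ contained in $D$, and let $\mathcal F$ be the set of polygons contained in $D$ and crossed by $r$. The elements of $\mathcal E$ and $\mathcal F$ are stable under $r$, so they are contained in $E$.

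By Lemma \ref{LemExtremal} (ii), an edge or polygon of $D$ which meets $D^-$ is an edge of $D^-$ or belongs to $\mathcal E\cup\mathcal F$. Together with Lemma \ref{LemExtremal} (iii), this gives the two equalities in (i). Connectedness holds because $D^+$, $D^-$ and $rD^-$ are convex and $\mathcal E$ is not empty.

Lemma \ref{LemExtremal} (i) and (ii), and their images under $r$, show that
\begin{equation}\label{EqPieces}
X_E=\bigcup_{e\in\mathcal E}X_e\ \cup\ \bigcup_{f\in\mathcal F}X_f .
\end{equation}
We now describe how these pieces meet. Each $e\in\mathcal E$ is of the form $\{w,rw\}$. Hence distinct elements of $\mathcal E$ are disjoint, and an element of $\mathcal E$ which meets $f\in\mathcal F$ is contained in $f$. If two distinct polygons $wW_T$ and $wW_{T'}$ of $\mathcal F$ share the vertex $w$, then $\supp\beta(w)\subset T\cap T'$. Thus $\beta(w)$ is simple, and the intersection $wW_{T\cap T'}$ of the two polygons belongs to $\mathcal E$. Up to homotopy, \eqref{EqPieces} is therefore a graph of spaces over the bipartite incidence graph $\Gamma$ of $\mathcal E$ and $\mathcal F$, the space of an edge $(e,f)$ being $X_e$.

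Let $Y\to X_E$ be the infinite cyclic covering defined by $\lk_r$. Since $\lk_r$ equals $1$ on each circle $X_e$, the preimage of $X_e$ is a line and the preimage of $X_f$ is connected. Thus $Y$ is again a graph of spaces over $\Gamma$. Since $\lk_r$ vanishes on $\pi_1(X_{rD^-})$, the complex $X_{rD^-}$ lifts to a subcomplex of $Y$. This subcomplex meets the preimage of $X_e$ in one point, and the preimage of $X_f$ in a copy of $X_{f\cap\h}$. So it is also a graph of spaces over $\Gamma$. By Lemma \ref{LemPolygon}, its inclusion in $Y$ induces an isomorphism on the fundamental group of every vertex space and every edge space. By van Kampen's theorem, $\pi_1(X_{rD^-})\to\pi_1(Y)=\ker\lk_r$ is an isomorphism.
\end{proof}

\subsection{The groups of convex sets}

\begin{proposition}\label{PropConvexSets}
Let $C\subset D$ be non-empty finite convex subsets of $W$. The morphism $\pi_1(X_C)\to\pi_1(X_D)$ is injective, and its image is relatively convex.
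\end{proposition}

\begin{proof}
The statement does not depend on the choice of a base point in $C$. We argue by induction on $|D|$, for all $C$ at once, and we may assume that $C\neq D$. By Proposition \ref{PropWalls} (ii), some half-space $\h$ contains $C$ but not $D$. Choose one for which $D\cap\h$ is maximal. It is extremal for $D$, and we use the notation of the previous subsection.

The set $rD^-$ is convex, as a translate of $D^-$. It is contained in $D^+$ by Lemma \ref{LemExtremal} (iii). Since $|D^+|<|D|$, the group $\pi_1(X_{rD^-})$ embeds in $\pi_1(X_{D^+})$ as a relatively convex subgroup. By Lemma \ref{LemNecklace} (ii), it embeds in $\pi_1(X_E)$ as a normal subgroup with quotient $\Z$, hence again as a relatively convex subgroup. Lemma \ref{LemNecklace} (i) and van Kampen's theorem give
\[
\pi_1(X_D)=\pi_1(X_{D^+})*_{\pi_1(X_{rD^-})}\pi_1(X_E).
\]
Thus $\pi_1(X_{D^+})$ embeds in $\pi_1(X_D)$, and it is relatively convex by Proposition \ref{PropAmalgam}. We conclude by applying the induction hypothesis to $C\subset D^+$ and using Remark \ref{RemConvex} (ii).
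\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLarge}]
By Proposition \ref{PropWalls} (ii), the complex $X$ is the directed union of the $X_D$, where $D$ ranges over the finite convex sets containing $1$. By Proposition \ref{PropConvexSets}, the group $P=\pi_1(X)$ is the directed union of its subgroups $\pi_1(X_D)$. Taking $C=\{1\}$ in the same proposition shows that each of them is left-orderable. Hence $P$ is left-orderable, and so is $A$ by Theorem \ref{ThmPure}.
\end{proof}

We now return to an arbitrary Coxeter matrix. Since an Artin group is the direct product of its irreducible factors, Theorem \ref{ThmInfinity} lets us combine our results:

\begin{corollary}\label{CorMixed}
Assume that for every $T\subset S$ which is free of infinity, each irreducible factor of $A_T$ is of spherical type or of large type. Then $A$ is left-orderable.
\end{corollary}

\begin{remark}\label{RemOpen}
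By Theorems \ref{ThmPure} and \ref{ThmInfinity}, ordering all Artin groups amounts to ordering the pure Artin groups which are irreducible and free of infinity. Our arguments do not do this, for example, in type $\widetilde E_8$ or for the triangle group with labels $2,3,7$.
\end{remark}

\section{Complex braid groups}

We refer to \cite{BMR} for the definition of the braid group of a finite complex reflection group, and we use the notation of Shephard and Todd.

\begin{corollary}\label{CorComplex}
The braid group of an irreducible complex reflection group other than $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$ and $G_{34}$ is left-orderable.
\end{corollary}

\begin{proof}
In rank one the braid group is $\Z$. By the classification, every other group in the statement appears in Table \ref{TableComplex}, which recalls a known description of its braid group. Link groups are left-orderable by \cite{HS}, and Artin groups of spherical type are left-orderable by Corollary \ref{CorSpherical}. The property passes to subgroups and to extensions with free kernel, which concludes the proof.
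\end{proof}

\begin{table}[hbt]
\centering
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}
\hline
Reflection group & Braid group & Reference\\
\hline
rank two & torus necklace group & Theorem \ref{ThmHaladjian}\\
\hline
real & Artin group of spherical type & \cite{Brieskorn}\\
\hline
$G_{25}$, $G_{26}$, $G_{32}$ & Artin group of type $A_3$, $B_3$, $A_4$ & \cite{BMR}\\
\hline
$G(de,e,n)$, $d\geq2$ & subgroup of the Artin group of type $B_n$ & \cite[\S3]{BMR}\\
\hline
$G(e,e,n)$ & maps onto the $n$-strand braid group with free kernel & \cite[\S3]{BMR}\\
\hline
$G_{31}$ & centraliser in the Artin group of type $E_8$ & \cite[\S12]{Bessis}\\
\hline
\end{tabular}
\medskip
\caption{The complex braid groups of Corollary \ref{CorComplex}.}
\label{TableComplex}
\end{table}

\end{document}
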